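\documentclass[reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\numberwithin{equation}{section}

\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\Pd}{\mathcal{P}_d}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\esc}{esc}
\DeclareMathOperator{\Res}{Res}

\begin{document}
\title[Decomposition of almost all $p$-adic polynomial systems]{On the decomposition of almost all $p$-adic polynomial dynamical systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37P05; Secondary 11S82, 37C40, 37P45}
\keywords{$p$-adic dynamical system, minimal decomposition, Palis conjecture, Collet--Eckmann condition}

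\begin{abstract}
Let $p>d\ge 2$. For almost every polynomial of degree $d$ over $\Qp$, we prove that almost every point of $\Qp$ has one of three behaviors. It escapes to infinity, or it falls into one of finitely many periodic balls carrying a minimal decomposition, or its orbit is equidistributed for one of finitely many absolutely continuous ergodic measures. This is a $p$-adic form of Palis' conjecture, with any number of critical points. We also show that subhyperbolic polynomials are dense over $\Qp$, whereas hyperbolic ones need not be.
\end{abstract}
\maketitle

\section{Introduction}

Let $p$ be a prime and let $\Pd$ be the set of polynomials of degree $d\ge2$ with coefficients in $\Qp$. It is an open subset of $\Qp^{d+1}$. The words ``almost every'' refer to Haar measure, in $\Pd$ as well as in $\Qp$. Our subject is the dynamical system $(\Qp,f)$ for $f\in\Pd$. Background can be found in \cite{Be3}.

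For $f\in\Zp[x]$, Fan and Liao \cite{FL} showed that $\Zp$ consists of finitely many periodic orbits, at most countably many clopen minimal sets conjugate to odometers, and points attracted by these. This \emph{minimal decomposition} depends on $f$ being $1$-Lipschitz. A polynomial with arbitrary coefficients may also have a chaotic part, the trace on $\Qp$ of its Julia set $J(f)\subset\Cp$. Our main theorem describes the whole system for almost every polynomial (see Theorems \ref{thm-typical} and \ref{thm-decomposition}). The \emph{basin} of a probability measure $\mu$ is the set of $x$ such that $\frac1n\sum_{j<n}\delta_{f^j(x)}$ tends weakly to $\mu$.

\medskip
\noindent{\bf Theorem A.} {\em Let $p>d\ge2$. For almost every $f\in\Pd$ there is a partition
$$\Qp=I\sqcup A\sqcup S\sqcup \mathcal N$$
with the following properties.\\
\indent {\rm 1)} The points of $I$ tend to infinity.\\
\indent {\rm 2)} The orbit of each point of $A$ enters one of at most $d-1$ balls. Each of these balls is mapped into itself by an iterate of $f$, which is affinely conjugate there to a polynomial of $\Zp[x]$ acting on $\Zp$, and so has a minimal decomposition.\\
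\indent {\rm 3)} $S$ is the union of the basins of finitely many (possibly no) ergodic invariant probability measures on $J(f)\cap\Qp$. They are absolutely continuous with respect to Haar measure and have positive Lyapunov exponent.\\
\indent {\rm 4)} $\mathcal N$ has measure zero.}
\medskip

Palis \cite{Pa} conjectured that a typical smooth system has finitely many attractors which govern the statistics of almost all orbits. Theorem A is the counterpart of this statement for $p$-adic polynomials, each periodic ball being counted as one attractor. For real quadratic polynomials the statement is a theorem of Lyubich \cite{Ly}, refined by Avila and Moreira \cite{AM}. Those results concern a single critical point. In Theorem A there may be many, and they may accumulate on each other.

Earlier descriptions of this kind over $\Qp$ restrict the critical orbits. The minimal decomposition was extended to homographies and to rational maps with good reduction in \cite{FFLW1,FFLW2}, and $p$-adic repellers were coded by subshifts of finite type in \cite{FLWZ}. Benedetto \cite{Be1,Be2} studied Fatou components and maps with no critical point in the Julia set. The closest result to ours is due to S.~Fan, Liao, Nie and Wang \cite{FLNW}. They decompose the dynamics of a rational map whose critical points in $J(f)\cap\mathbb P^1(\Qp)$ have finite orbits. We call such a map \emph{subhyperbolic over $\Qp$}, and \emph{hyperbolic over $\Qp$} if there is no such critical point at all. Rivera-Letelier \cite{RL} constructed polynomials over $\Qp$ with recurrent non-periodic critical points, and Nie \cite{Nie} studied Lyapunov exponents at the critical values of individual polynomials.

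Theorem A comes from a control of the critical orbits of almost every polynomial. This control also gives the Collet--Eckmann condition and polynomial recurrence, as in \cite{AM} (see Theorem \ref{thm-CE}).

\medskip
\noindent{\bf Theorem B.} {\em Let $p>d\ge2$. For almost every $f\in\Pd$ there are $\gamma>1$ and $C>0$ such that
$$|(f^n)'(f(c))|\ge\gamma^n\qquad\text{and}\qquad |f^n(c)-c'|\ge n^{-C}$$
for all critical points $c\in J(f)\cap\Qp$ and $c'\in\Cp$ and all large $n$.}
\medskip

Hyperbolic maps, and hence subhyperbolic maps, have been conjectured to be dense (see \cite[Section 1]{FLNW}, which refers to \cite{Be2}). When the coefficients must stay in $\Qp$, the two classes behave differently (see Theorems \ref{thm-sub} and \ref{thm-example}).

\medskip
\noindent{\bf Theorem C.} {\em Let $p>d\ge2$. The polynomials which are subhyperbolic over $\Qp$ are dense in $\Pd$.}

\medskip
\noindent{\bf Theorem D.} {\em For $p=13$ and $d=12$ there is a non-empty open set of $f\in\Pd$ such that $J(f)\cap\Qp$ contains both $\Zp$ and a critical point.}
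\medskip

A finite critical orbit imposes one of countably many non-trivial algebraic conditions. So almost every polynomial of this open set falls outside the scope of \cite{FLNW}, and has $S\neq\emptyset$.

The proof explores the parameter space digit by digit. A small ball around a critical value is iterated until it hits a critical point. We show that the next digit of its position there is uniformly distributed, given everything revealed before. This is a $p$-adic version of the parapuzzle of Branner and Hubbard \cite{BH}. Non-archimedean parameter spaces were related to dynamical planes by Kiwi \cite{Ki} and by Kiwi and Nie \cite{KN}, over algebraically closed fields. The necessary transversality comes from an ultrametric form of Thurston's contraction of quadratic differentials, as used over $\mathbb C$ in \cite{Ep,Le,Ts}. There is then a dichotomy in the spirit of \cite{Ly}. Either some critical points have a definite chance of being trapped in a periodic ball, or we are in a position to start a parameter exclusion like those of \cite{Ja,BC}.

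The hypothesis $p>d$ is essential to our proof of transversality. We do not treat the primes $p\le d$, nor the orbits of critical points outside $\Qp$, which the system $(\Qp,f)$ does not see.

Section \ref{sec-balls} concerns the action of one polynomial on balls. Sections \ref{sec-boxes} and \ref{sec-trans} set up the digits in the parameter space, and Section \ref{sec-prob} contains the probabilistic argument. Theorems A and B are completed in Section \ref{sec-decomp}, and Theorems C and D are proved in Section \ref{sec-examples}.

\section{Induced dynamics on balls}\label{sec-balls}

From now on $p>d\ge2$, so $p$ is odd. We normalize $|p|=1/p$. A \emph{disk} is a set $D(a,r)=\{z\in\Cp:|z-a|\le r\}$ with $r\in p^{\mathbb Q}$. It is a \emph{ball} if we can take $a\in\Qp$ and $r=p^{-j}$ with $j\in\mathbb Z$. Then $j=\lev D(a,r)$ is its \emph{level}, and $w=p^{-j}(z-a)$ is its \emph{normalized coordinate} for the centre $a$. A ball $B$ of level $j$ has $p$ \emph{children} of level $j+1$ and one \emph{parent} $\widehat B$ of level $j-1$.

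For a polynomial $g$ and a disk $D$, put $|g|_D=\sup_D|g|$. This norm is multiplicative, and we extend it multiplicatively to rational functions. Let $f\in\Pd$ and write $f(z)=\sum f_j(z-a)^j$. The image of $D=D(a,r)$ is a disk of radius $\max_{j\ge1}|f_j|r^j$, so the image of a ball is a ball. Since $|j|=1$ for $1\le j\le d$,
\begin{equation}\label{eq-radius}
\rad f(D)=|f'|_D\,\rad D .
\end{equation}

A ball $D(a,r)$ is called \emph{critical} if $|c-a|<pr$ for some critical point $c\in\Cp$. For $c\in\Qp$ this simply means $c\in D(a,r)$. The balls attached in this way to a given $c$ are nested, and their levels are bounded above unless $c\in\Qp$. The parent of a critical ball is critical.

\begin{lem}\label{lem-noncrit}
On a non-critical ball $B$ the map $f$ is a similarity, and $f(\widehat B)$ is the parent of $f(B)$.
\end{lem}

\begin{proof}
Let $B=D(a,r)$. Factoring $f'$ gives $|f'|_{\widehat B}=|f'|_B=|f_1|$. Hence $|f_j|r^{j-1}<|f_1|$ for $j\ge2$, which is the first claim. The second follows from \eqref{eq-radius}.
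\end{proof}

In particular $f$ maps $B\cap\Qp$ bijectively onto $f(B)\cap\Qp$, and children onto children. We say that $f^n$ maps $B$ \emph{regularly} if $B,f(B),\dots,f^{n-1}(B)$ are non-critical. If $B$ has a critical iterate, the first one is its \emph{hit} $H(B)=f^{n(B)}(B)$, where $n(B)\ge0$.

Fix a ball $B_0=D(0,M)$ containing all critical points and such that $|f(z)|\ge p|z|$ for $|z|\ge M$. Then $f^{-1}(B_0)\subset B_0\subsetneq f(B_0)$. Every disk is of exactly one of three types. It is \emph{escaping} if some iterate is disjoint from $B_0$, \emph{bounded} if all iterates lie in $B_0$, and \emph{mixed} if some iterate strictly contains $B_0$. The type is preserved by $f$. The Julia set $J(f)$ is the set of points all of whose surrounding disks are mixed. A non-critical mixed ball lies in $B_0$. Every mixed ball has a hit, and the radii of its iterates tend to infinity.

\begin{lem}\label{lem-child}
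Let $B'$ be a non-escaping child of a mixed ball $B$. Then $B'$ has a hit, and $H(B')$ is a child of $f^{n(B')}(B)$.
\end{lem}

\begin{proof}
As long as $f^n$ maps $B'$ regularly, $f^n(B')$ is a child of $f^n(B)$ by Lemma \ref{lem-noncrit}. If this went on forever, the radius of $f^n(B')$ would tend to infinity. Since $f^n(B')$ meets $B_0$, it would eventually contain $B_0$ and be critical.
\end{proof}

The next statement is a form of known results on Fatou components \cite{Be1,Tr}.

\begin{prop}\label{prop-fatou}
There are at most $d-1$ balls, each mapped into itself by an iterate of $f$, such that every bounded ball has an iterate inside one of them.
\end{prop}

\begin{proof}
Let $\mathcal E$ be the set of bounded critical balls with mixed parent. At most one of them is attached to each critical point. Any bounded ball lies in a maximal bounded ball. The latter has a mixed parent, so its hit is in $\mathcal E$ by Lemma \ref{lem-child}. Applying this to $f(E)$ for $E\in\mathcal E$, we get a map of $\mathcal E$ to itself. Its periodic elements are the required balls.
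\end{proof}

Thus the fact that a given ball is not mixed is witnessed by finitely many of its images. It therefore persists under small perturbations of $f$.

Suppose now that the critical points of $f$ are simple. Let $c_1,\dots,c_m$ be those in $J(f)\cap\Qp$. Put $v_l=f(c_l)$, $|f''(c_l)|=p^{-\alpha_l}$ and
$$D_l(j)=D(c_l,p^{-j}),\qquad U_l(k)=D(v_l,p^{-k}).$$
Choose $j_0\ge1$ so large that for $j\ge j_0$ the ball $D_l(j)$ lies in $B_0$, is attached to no other critical point, and satisfies
\begin{equation}\label{eq-square}
p^{-2j-\alpha_l}\bigl(f(c_l+p^jw)-f(c_l)\bigr)\equiv u_lw^2\pmod p,\qquad u_l\in\Zp^*.
\end{equation}
Congruences between polynomials or series are meant coefficientwise. The balls $D_l(j)$ with $j\ge j_0$ are called \emph{deep}. We have $f(D_l(j))=U_l(2j+\alpha_l)$. The other mixed critical balls contained in $f(B_0)$ are called \emph{core} balls. There are finitely many of them, and $B_0$ is one. The hit of a mixed ball contained in $f(B_0)$ is deep or core. Let $j_1$ be an upper bound for the levels of the hits of the mixed children of core balls.

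By \eqref{eq-square} and Lemma \ref{lem-noncrit}, the children of a deep ball behave as follows.

\begin{lem}\label{lem-deep}
Let $D=D_l(j)$ be deep and let $D^+=H(f(D))$. The \emph{central} child $D_l(j+1)$ is deep. Each of the other children is mapped regularly, in $1+n(f(D))$ steps, onto a child of $D^+$.
\end{lem}

\begin{defn*}
A polynomial $f\in\Pd$ is \emph{typical} if its critical points are simple and the levels $y_i(k)=\lev H(U_i(k))$ satisfy
\begin{equation}\label{eq-typical}
\sum_{k=1}^n2^{y_i(k)}=O(n)\qquad(1\le i\le m).
\end{equation}
\end{defn*}

\section{Boxes of parameters}\label{sec-boxes}

Fix $f_0\in\Pd$ with simple critical points. The data $m,\alpha_l,j_0,j_1$ and the core balls will be those of $f_0$, and we choose a centre in $\Qp$ for each core ball. We first embed $f_0$ in a family of piecewise polynomial maps in which the critical values move freely.

For a mixed ball $B$ let $\esc(B)$ be the least $n$ with $f_0^n(B)\not\subset B_0$. Given a large integer $R$, let $K_l$ be the least $k$ with $\esc(U_l(k))\ge R$. It exists because $v_l$ has a bounded orbit, and it tends to infinity with $R$ because $v_l\in J(f_0)$. Let $V_l$ be the largest deep ball $D_l(j)$ with $2j+\alpha_l\ge K_l$. Let $\mathcal B$ be the finite set formed by the mixed children of core balls and the balls $U_i(k)$ with $2j_0+\alpha_i\le k\le K_i$.

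\begin{lem}\label{lem-avoid}
If $R$ is large, the balls $f_0^t(B)$ with $B\in\mathcal B$ and $0\le t<n(B)$ are disjoint from all the $V_l$.
\end{lem}

\begin{proof}
For the children of core balls this is clear, since $V_l$ shrinks to $c_l$. Let $B=U_i(k)$ with $k\le K_i$, so that $\esc(\widehat B)<R$. If the non-critical ball $f_0^t(B)$ met $V_l$, it would be strictly contained in $V_l$. By Lemma \ref{lem-noncrit} we would have $f_0^t(\widehat B)\subset V_l$, and so $f_0^{t+1}(\widehat B)\subset U_l(K_l)$. This gives $\esc(\widehat B)\ge R$, a contradiction.
\end{proof}

Fix such an $R$. For $(\lambda,e)\in\Zp^{d+1}\times\Zp^m$ put
$$f_\lambda(z)=f_0(z)+p^L\sum_{j=0}^d\lambda_jz^j,\qquad F=f_\lambda+\sum_{l=1}^m p^{K_l}e_l\mathbf 1_{V_l}.$$
Here $L$ is any integer so large that the following hold.
\begin{itemize}
\item $f_\lambda$ has degree $d$ and simple critical points. The continuation $c_l$ of the $l$-th one is a convergent power series in $\lambda$ with values in $V_l$, and \eqref{eq-square} holds for $f_\lambda$ as a congruence of series in $(\lambda,w)$. The remaining critical points are not in $J(f_\lambda)\cap\Qp$.
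\item The core balls remain critical for $f_\lambda$, and their non-mixed children remain non-mixed.
\item For $B\in\mathcal B$, the map $f_\lambda^{n(B)}$ sends $B$ regularly onto $H(B)$, and in normalized coordinates it does not depend on $\lambda$ modulo $p$. Here $n(B)$ and $H(B)$ refer to $f_0$, and the centres $c_l$ and $f_\lambda(c_l)$ move with $\lambda$.
\end{itemize}
For any parameter we put $v_l=F(c_l)$ and define $D_l(j)$ and $U_l(k)$ as before, with centres $c_l$ and $v_l$. Critical balls are those of $f_\lambda$.

Let $\Zp\langle s\rangle$ be the ring of power series in $s=(s_1,\dots,s_N)$ whose coefficients lie in $\Zp$ and tend to $0$. A \emph{system of coordinates} is an $N$-tuple of such series whose reductions generate $\mathbb F_p[s]$. It defines an automorphism of $\Zp\langle s\rangle$, hence an isometric bijection of $\Zp^N$, which preserves Haar measure. A \emph{chart} is a map $s\mapsto(\lambda(s),e(s))$ on $\Zp^N$ with components in $\Zp\langle s\rangle$.

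\begin{defn*}
A \emph{box} consists of a chart, integers $k_i\ge K_i$, a division of the indices $1,\dots,m$ into \emph{alive} and \emph{dead} ones, and the following data.

The \emph{settled nodes} are the pairs $(i,k)$ with $2j_0+\alpha_i\le k<k_i$. The \emph{open nodes} are the pairs $(i,k_i)$ with $i$ alive. Each node carries a time $n\ge0$ and a hit, which is a core ball or a deep ball $D_l(j)$. The time, the core ball and the pair $(l,j)$ do not depend on $s$. If the hit is $D_l(j)$, the pair $(l,2j+\alpha_l)$ is the \emph{successor} of the node. We require:
\begin{itemize}
\item[(B1)] For each node $(i,k)$ and each $s$, the map $F^n$ sends $U_i(k)$ regularly onto the hit. In normalized coordinates it is given by a series $\Psi\in\Zp\langle s,w\rangle$ with
$$\Psi(s,w)\equiv\phi(s)+uw\pmod p,\qquad \phi=\Psi(\cdot,0),\quad u\in\Zp^*.$$
\item[(B2)] For a settled node, $\phi$ is constant modulo $p$. The series $\phi_i$ of the open nodes $(i,k_i)$ are part of a system of coordinates.
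\item[(B3)] The successor of a settled node is a settled node, and the successor map has no cycle among settled nodes.
\item[(B4)] If $i$ is dead and $e(s)=0$, then $U_i(k_i)$ is not mixed for $f_{\lambda(s)}$.
\end{itemize}
\end{defn*}

An alive index $i$ is \emph{blocked by $l$} if its open node has a successor $(l,k)$ with $k\ge k_l$. If it is blocked by no index, it is \emph{free}. Suppose that $i$ is blocked by $l$ and $e(s)=0$. Then a positive iterate of $f_{\lambda(s)}$ maps $U_i(k_i)$ into $U_l(k_l)$. So if $l$ is dead, or if $i$ lies on a cycle of indices each blocked by the next, we may declare $i$ dead without violating (B4). \emph{We always do this at once, as often as possible.}

The two basic facts about boxes are the following.

\begin{prop}\label{prop-initial}
The identity chart, with $k_i=K_i$ and all indices alive, is a box. It has $(\lambda,\phi_1,\dots,\phi_m)$ as a system of coordinates.
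\end{prop}

\begin{prop}\label{prop-refine}
Let $i$ be a free index of a box and let $a\in\{0,\dots,p-1\}$. Then the set $\{\phi_i\equiv a\bmod p\}$ is parametrized by a box in which $k_i$ is replaced by $k_i+1$. The old nodes keep their times and hits, and $\phi_i$ is the only coordinate which is changed. One of the following occurs.\\
\indent {\rm 1)} The index $i$ dies.\\
\indent {\rm 2)} The hit of the new node has level at most $j_1$.\\
\indent {\rm 3)} The successor of the new node is $(l,k+2)$, where $(l,k)$ is an iterated successor of the old node $(i,k_i)$.\\
If the old hit is deep and $a=0$, the new hit is its central child and the time is unchanged. This is the only situation in which $(l,k)$ in {\rm 3)} is the first successor.
\end{prop}

We call this operation \emph{refining $i$}, and we call $a$ the \emph{digit}.

\medskip
\textit{Proof of Proposition \ref{prop-initial}.} Give each node the time and hit which it has for $f_0$. By Lemma \ref{lem-avoid} and the choice of $L$, condition (B1) holds with
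$$\Psi\equiv\text{const}+u\,(w+p^{K_i-k}e_i)\pmod p.$$
This gives (B2) and the statement on coordinates. Passing to the successor strictly decreases $\esc$, which gives (B3). \qed

\medskip
\textit{Proof of Proposition \ref{prop-refine}.} Write $\phi_i=a+pt$ and let $s'$ denote the other coordinates. We use $(t,s')$ as coordinates of the new chart. The old nodes satisfy (B1)--(B3), the node $(i,k_i)$ being now settled. It remains to follow the ball $U=U_i(k_i+1)$.

Say that $U$ is \emph{in position} in a deep or core ball $D$ if some $F^n$ maps $U$ regularly onto a child of $D$, for all $(t,s')$, and is given in the normalized coordinates of $U$ and $D$ by a series
$$\Theta=b+p\,\Xi,\qquad \Xi\equiv u_1t+u_2w+g(s')\pmod p,$$
with $b\in\{0,\dots,p-1\}$ and $u_1,u_2\in\Zp^*$. The old series $\Psi$ of $(i,k_i)$ satisfies $\Psi(s,pw)\equiv a+p(t+uw)$ modulo $p^2$. So $U$ is in position in the old hit, with $b=a$. Starting from there, we proceed according to three cases.

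\emph{Case 1: $D=D_l(j)$ is deep and $b\ne0$.} Put $k=2j+\alpha_l$. By induction $(l,k)$ is an iterated successor of $(i,k_i)$. It is settled in the old box, because $i$ is free and by (B3). On the child in question, the map $F$ to $U_l(k)$ is given in normalized coordinates by a series congruent to $u_lw^2$. This is \eqref{eq-square} if $D\subset V_l$. Otherwise the child is disjoint from $V_l$ and $k<K_l$, so the additional term $-p^{K_l-k}e_l$ vanishes modulo $p$.

Composing with the series of the settled node $(l,k)$, we obtain a series $G=G_0(w)+pG_1(\phi_i,s',w)$ in the \emph{old} coordinates, with $G_0(w)=\text{const}+uw^2$ and $u\in\Zp^*$. Then
$$G(a+pt,s',\Theta)\equiv G_0(b)+p\bigl(G_0'(b)\,\Xi+G_1(a,s',b)\bigr)\pmod{p^2}.$$
Since $G_0'(b)=2ub$ is a unit, $U$ is in position in the hit of $(l,k)$, and we continue from there. By (B3) this case occurs only finitely many times.

\emph{Case 2: $D$ is deep and $b=0$.} The new hit is the central child of $D$, and the new series $\Psi$ is $\Xi$. This is alternative 3).

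\emph{Case 3: $D$ is a core ball.} Let $D'$ be the child determined by $b$. If $D'$ is not mixed for $f_0$, we declare $i$ dead, and (B4) holds by the choice of $L$. Otherwise $D'\in\mathcal B$ and the new hit is $H(D')$. By Lemma \ref{lem-avoid} and the choice of $L$, the new series $\Psi$ is congruent to $\text{const}+u\,\Xi$ with $u\in\Zp^*$. This is alternative 2).

If $i$ has not died, (B1) holds for the new node. Its series $\phi$ is congruent to a unit times $t$ plus a series in $s'$, so it can replace $t$ as a coordinate. \qed

\begin{lem}\label{lem-progress}
Go through the indices cyclically forever, refining each one which is free at its turn, with arbitrary digits. Then every index which never dies is refined infinitely often.
\end{lem}

\begin{proof}
An index which never dies and is refined finitely often is eventually blocked forever, necessarily by an index of the same kind. Such indices would thus contain a blocked cycle, whose members would have died.
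\end{proof}

\section{Transversality}\label{sec-trans}

We now remove the auxiliary parameters $e$.

\begin{prop}\label{prop-trans}
There is a box with $e=0$ such that $s\mapsto f_{\lambda(s)}$ is an analytic diffeomorphism onto a neighborhood of $f_0$ in $\Pd$.
\end{prop}

The proof needs a maximum principle. For a rational function $Q$ over $\Cp$, thought of as the quadratic differential $Q\,dz^2$, put
$$f_*Q(w)=\sum_{f(z)=w}\frac{Q(z)}{f'(z)^2},\qquad \|Q\|_D=(\rad D)^2|Q|_D,\qquad \|Q\|=\sup_{D\subset B_0}\|Q\|_D,$$
where $D$ runs over disks. For $x,y\in\Cp$ we have
\begin{equation}\label{eq-poles}
\Bigl\|\frac1{z-x}\Bigr\|\le M,\qquad \Bigl\|\frac1{z-x}-\frac1{z-y}\Bigr\|\le|x-y| .
\end{equation}

\begin{lem}\label{lem-max}
Let $f\in\Pd$. If $Q$ vanishes at infinity and its poles are simple and lie in $J(f)$, then $\|Q\|\le\|Q-f_*Q\|$.
\end{lem}

\begin{proof}
The preimage of a disk $D$ is a finite union of disks $D'$ with $f(D')=D$. Take $w\in D$ outside a suitable finite union of residue classes of $D$. Then $|f_*Q(w)|=|f_*Q|_D$, and every preimage $z\in D'$ of $w$ satisfies $|Q(z)|=|Q|_{D'}$ and $|f'(z)|=|f'|_{D'}$. So \eqref{eq-radius} gives
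\begin{equation}\label{eq-push}
\|f_*Q\|_D\le\max_{f(D')=D}\|Q\|_{D'} .
\end{equation}

Assume $Q\neq0$. If $D$ contains no pole, $\|Q\|_D$ increases strictly when $D$ is enlarged to the smallest disk containing a pole. If $x$ is a pole, $\|Q\|_{D(x,r)}$ is a continuous piecewise monomial function of $r$ which tends to $0$ with $r$. Hence the supremum $\|Q\|$ is attained, and there is $\varepsilon>0$ such that every maximizing disk contains $D(x,\varepsilon)$ for some pole $x$.

Suppose $\|Q\|>\|Q-f_*Q\|$. Then $\|f_*Q\|_D=\|Q\|$ for every maximizing disk $D$. By \eqref{eq-push}, $D$ is the image of another maximizing disk. So for each $n$ some maximizing disk has its $n$-th image inside $B_0$. This is impossible, since the finitely many disks $D(x,\varepsilon)$ are mixed.
\end{proof}

\textit{Proof of Proposition \ref{prop-trans}.} We may assume $m\ge1$. Start from the box of Proposition \ref{prop-initial} and refine as in Lemma \ref{lem-progress}, always choosing the digit of the base point $(\lambda,e)=(0,0)$. No index dies, by (B4). We can therefore cut the process into stretches in each of which every index is refined. After $\nu$ stretches the coordinates are $(\lambda,\phi)=(\lambda,\phi_1,\dots,\phi_m)$, and the chart is a diffeomorphism onto an open neighborhood of the base point.

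During a stretch the previous $\phi_i$ become constant modulo $p$. By induction, after $\nu$ stretches $e$ is congruent modulo $p^\nu$ to a series in $\lambda$ alone, and these series converge. Thus there is $E\in\Zp\langle\lambda\rangle^m$ with $E(0)=0$ such that
\begin{equation}\label{eq-E}
e\equiv E(\lambda)\pmod{p^\nu}\qquad\text{after $\nu$ stretches.}
\end{equation}

\emph{Step 1: the derivative $dE(0)$ is surjective.} Write $f=f_0$. Let $a\in\Zp^m$ satisfy $a\cdot dE(0)=0$. We must show $a=0$. Differentiating \eqref{eq-E} at the base point gives $b_i\in p^\nu\Zp$ such that
\begin{equation}\label{eq-mu}
\eta:=\sum_ib_i\,d\phi_i=a\cdot de+O(p^\nu)\,d\lambda .
\end{equation}
We identify a tangent vector with the variation $\chi$ of $F$ which it produces. Then \eqref{eq-mu} says that $\eta(\mathbf 1_{V_l})=p^{-K_l}a_l$, and that $\eta(\chi)\to0$ as $\nu\to\infty$ for each polynomial $\chi$ of degree at most $d$. We extend these linear forms to $\Cp$.

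Fix $i$ and put $x_j=f^j(c_i)$. Let the open node of $i$ have time $n-1$ and a hit of level $h$ with centre $z_*$. Thus $x_n$ lies in the hit, and $x_1,\dots,x_{n-1}$ are not critical. Put $\omega_j=p^{-h}(f^{n-j})'(x_j)$ for $1\le j\le n$. Let $\epsilon=1$ if the hit is deep and $\epsilon=0$ if it is a core ball. In the deep case $z_*$ is a critical point, whose variation is $-\chi'(z_*)/f''(z_*)$. By the chain rule,
\begin{equation}\label{eq-dphi}
d\phi_i(\chi)=\sum_{j=0}^{n-1}\omega_{j+1}\chi(x_j)+\epsilon\,\omega_n\frac{\chi'(z_*)}{f''(z_*)},
\end{equation}
the last term being omitted if $\epsilon=0$. We take this as the definition of $d\phi_i(\chi)$ for any $\chi$ analytic near the $x_j$ and the critical points. Let
$$Q_i(z)=\sum_{j=1}^{n-1}\frac{\omega_j}{z-x_j}+\frac{\epsilon\,\omega_n}{z-z_*}.$$
Its poles lie in $J(f)$. Since $\omega_j=f'(x_j)\omega_{j+1}$, formula \eqref{eq-dphi} can be rewritten as
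\begin{equation}\label{eq-res}
d\phi_i(\chi)=\sum_x\Res_x\frac{Q_i\chi}{f'}+\sum_{f'(c)=0}\sigma_{i,c}\,\chi(c).
\end{equation}
Here $x$ runs over the poles of $Q_i/f'$, and $\sigma_{i,c}=\delta_{c,c_i}\omega_1-\Res_c(Q_i/f')$.

Take $\chi=1/(w-f)$. By the residue theorem, the first sum in \eqref{eq-res} is $f_*Q_i(w)$. By \eqref{eq-dphi}, the left side is $\sum_{j=1}^n\omega_j/(w-x_j)$. Therefore
\begin{equation}\label{eq-defect}
(Q_i-f_*Q_i)(w)=\sum_c\frac{\sigma_{i,c}}{w-f(c)}+p^{-h}\Bigl(\frac{\epsilon}{w-z_*}-\frac1{w-x_n}\Bigr).
\end{equation}
By \eqref{eq-poles}, the norm of the last term is bounded independently of $\nu$. Indeed $|x_n-z_*|\le|p^h|$, and $h$ takes finitely many values when $\epsilon=0$.

Put $Q=\sum b_iQ_i$ and $\sigma_c=\sum b_i\sigma_{i,c}$. If $\chi$ is a polynomial of degree at most $d-2$, the residues in \eqref{eq-res} add up to zero. Taking for $\chi$ the Lagrange polynomials of the $d-1$ critical points, we see that $\sigma_c\to0$ as $\nu\to\infty$. As $b_i\to0$ too, \eqref{eq-defect} gives $\|Q-f_*Q\|\to0$. By Lemma \ref{lem-max}, $\|Q\|\to0$. Finally, \eqref{eq-res} with $\chi=\mathbf 1_{V_l}$ gives
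$$p^{-K_l}a_l=\sum_{x\in V_l}\Res_x\frac Q{f'}+\sigma_{c_l}.$$
This sum of residues is the coefficient of $(z-c_l)^{-1}$ in the Laurent expansion of $Q/f'$ on a thin annulus around $V_l$. Its absolute value is at most $|Q/f'|_{V_l}\rad V_l$, which tends to $0$. Hence $a_l=0$.

\emph{Step 2: the slice $e=0$.} By Step 1 there are an integer $h\ge0$ and an injective linear map $T$ of $\Zp^{d+1}=\Zp^m\times\Zp^{d+1-m}$ to itself with $dE(0)T(\lambda',\lambda'')=p^h\lambda'$. Take $r>h$ and $\nu>r+h$. In the box obtained after $\nu$ stretches, substitute $\lambda=p^rT(\lambda',\lambda'')$. By \eqref{eq-E},
$$p^{-r-h}e\equiv\lambda'\pmod p .$$
So $(p^{-r-h}e,\lambda'',\phi)$ is a system of coordinates of this smaller box, whose chart is still a diffeomorphism onto an open neighborhood of the base point. Setting $e=0$ gives the required box, with coordinates $(\lambda'',\phi)$. \qed

\section{Recurrence of the critical orbits}\label{sec-prob}

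\begin{thm}\label{thm-typical}
Almost every $f\in\Pd$ is typical.
\end{thm}

Polynomials with a multiple critical point form a null set. The others are covered by countably many of the neighborhoods of Proposition \ref{prop-trans}. So we fix one box with $e=0$ and choose $s$ at random according to Haar measure. We refine repeatedly, always keeping the box which contains $s$. Conditionally on the past, $s$ is uniformly distributed in the current box. Hence \emph{the digits are independent and uniformly distributed}, whatever rule we use to select the next free index.

Define the \emph{margin} of a node to be $k_l-k$ if it has a successor $(l,k)$ with $l$ alive, and $\infty$ otherwise. The margin of a given node never decreases. The margin of an alive index is that of its open node, and the index is free exactly when its margin is at least $1$. Put $k_*=2j_1+\max_l\alpha_l$. For $W\ge1$, call a box \emph{$W$-good} if all its nodes have margin at least $W$ and $k_l\ge k_*+W$ for all alive $l$.

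\begin{lem}\label{lem-reach}
For each $W$ there is a rule of refinement which almost surely reaches a $W$-good box in finitely many steps.
\end{lem}

\begin{proof}
Draw an arrow $i\to l$ between alive indices when the open node of $i$ has a successor of the form $(l,k)$. Call a cycle of arrows \emph{short} if all its indices have margin less than $W+2$. We repeat the following instruction.

If there is a short cycle, we make an \emph{attempt} on it: we keep refining free indices of this cycle until a non-zero digit occurs or the cycle dies. If there is none, we go once through the alive indices and refine each one whose margin is at least $W+2$ at its turn.

During an attempt, a zero digit at $i$ preserves the cycle. It lowers the margin of $i$ by $2$ and raises that of the preceding index by $1$ (these indices coincide for a loop). So the sum of $\max(\text{margin},-1)$ over the cycle drops by at least $1$. After at most $m(W+2)$ zero digits all indices of the cycle are blocked, and they die. Thus each attempt kills an index with conditional probability at least $p^{-m(W+2)}$. Almost surely there are only finitely many attempts.

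Consider the process after the last attempt and the last death. Every surviving index is refined infinitely often. Indeed, a survivor which is refined finitely often keeps a margin less than $W+2$, so its arrow points to a survivor of the same kind. This would produce a permanent short cycle.

Consequently we eventually have $k_l\ge k_*+W$ for all survivors, and the finitely many nodes settled before the end of the last attempt acquire margin at least $W+2$. Nodes settled later have such a margin from the moment they are settled. From then on, by Proposition \ref{prop-refine}, each new open node has margin at least $W$. Once every survivor has been refined again, the box is $W$-good.
\end{proof}

\begin{lem}\label{lem-barrier}
In a $W$-good box, $f_{\lambda(s)}$ is typical outside a set of probability at most $16m\sum_{t\ge0}2^{-(W+t)/8}$.
\end{lem}

\begin{proof}
Let $k_l^0$ be the values of $k_l$ in the given box. Define the \emph{height} of $(l,k)$ as $\max(0,k-k_l^0+W)$ if $l$ is alive in this box, and as $0$ otherwise. The open nodes have height $W$, and all successors of existing nodes have height $0$. A successor produced later by alternative 2) of Proposition \ref{prop-refine} also has height $0$.

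In each of the rounds $t=0,1,2,\dots$ we refine every alive index once. We stop if we meet a blocked index. Let $a_i(t)$ be the digit of $i$ in round $t$. If there is no such digit, we take an independent uniform one in its place. Put $Z_i(0)=0$ and
$$Z_i(t+1)=\begin{cases}Z_i(t)+2&\text{if }a_i(t)=0,\\ Z_i(t)/4+2&\text{otherwise.}\end{cases}$$
By Jensen's inequality and $p\ge3$, the numbers $M_t=\mathbb E\,2^{Z_i(t)/2}$ satisfy $M_{t+1}\le\frac23M_t+2M_t^{1/4}$. Hence $M_t\le16$ for all $t$. By Markov's inequality, the event
$$\mathcal G=\{Z_i(t)\le(W+t)/4\ \text{ for all } i,t\}$$
fails with probability at most the bound in the statement.

Extend the digits to negative $t$. The recursion is monotone, so its solutions started from $0$ at time $-n$ increase with $n$ to a stationary process $Z_i^*\ge Z_i$, with $\mathbb E\,2^{Z_i^*(t)/2}\le16$. By the ergodic theorem, almost surely
\begin{equation}\label{eq-Z}
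\sum_{t<n}2^{Z_i(t)/2}=O(n).
\end{equation}

Let $Y_i(t)$ be the height of the successor of the node $(i,k_i^0+t)$, or $0$ if there is none. We claim that on $\mathcal G$ we never stop and $Y_i(t)\le Z_i(t)$. Suppose this holds up to $t$. Then the successor of a node of height $h\le W+t$ has height at most $h/4$. In particular each alive index is free at its turn in round $t$. Moreover the second and later successors of $(i,k_i^0+t)$ have height at most $Y_i(t)/4$. Proposition \ref{prop-refine} now gives $Y_i(t+1)\le Y_i(t)+2$ in all cases, and $Y_i(t+1)\le Y_i(t)/4+2$ if $a_i(t)\ne0$. This proves the claim.

A critical point of $f_{\lambda(s)}$ lying in $J(f_{\lambda(s)})\cap\Qp$ is one of the $c_i$, and by (B4) the index $i$ never dies. By (B1), $y_i(k)$ is the level of the hit of the node $(i,k)$. This hit is a core ball, or the node has a successor $(l,2y_i(k)+\alpha_l)$. If $l$ was dead from the start, that successor is one of its finitely many settled nodes. In every case $y_i(k_i^0+t)\le Y_i(t)/2+C$, with $C$ independent of $t$. So on $\mathcal G$, \eqref{eq-Z} implies \eqref{eq-typical}.
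\end{proof}

\textit{Proof of Theorem \ref{thm-typical}.} By Lemma \ref{lem-reach}, our box is, up to a null set, a countable disjoint union of $W$-good boxes. Apply Lemma \ref{lem-barrier} to each of them and let $W\to\infty$. \qed

\section{Decomposition of typical polynomials}\label{sec-decomp}

In this section $f$ is a fixed typical polynomial, and $C$ denotes various constants depending on $f$. Let $\Lambda=|f'|_{B_0}>1$, a Lipschitz constant of $f$ on $B_0$. By \eqref{eq-typical},
\begin{equation}\label{eq-log}
y_i(k)\le\log_2k+C .
\end{equation}
We may therefore enlarge $j_0$, changing the core and $j_1$ accordingly, so that
\begin{equation}\label{eq-quarter}
\lev D^+\le\tfrac14\lev D\qquad\text{for every deep ball }D.
\end{equation}
Put $n_i(k)=n(U_i(k))$. For a deep or core ball $D$, let $\tau(D)$ be the largest value of $n(D')$ over its mixed children $D'$, or $0$ if there are none.

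\begin{lem}\label{lem-time}
We have $n_i(k)=O(k)$ and $\tau(D)=O(1+|\lev D|)$.
\end{lem}

\begin{proof}
The function $\tau$ is bounded on core balls. Lemmas \ref{lem-noncrit} and \ref{lem-deep} give
\begin{align}
n_i(k)\le n_i(k+1)&\le n_i(k)+\tau\bigl(H(U_i(k))\bigr),\label{eq-step}\\
\tau(D_l(j))&\le1+n_l(2j+\alpha_l)+\tau(D_l(j)^+)\qquad(j\ge j_0).\label{eq-tau}
\end{align}
Let $T(k)=\max_in_i(k)$. By \eqref{eq-quarter} and \eqref{eq-tau}, a deep ball of level $j$ has $\tau\le C+j(1+T(2j+C))$. With \eqref{eq-log} and \eqref{eq-step}, this gives for large $k$
$$T(k+1)\le T(k)+k^{1/4}\bigl(1+T(\lfloor k^{1/4}\rfloor)\bigr).$$
By induction $T(k)=O(k^2)$. Hence $\tau(D)\le C(1+|\lev D|^3)\le C\,2^{\lev D}$. Now \eqref{eq-step} and \eqref{eq-typical} give $T(k)=O(k)$. Inserting this in \eqref{eq-tau} and using \eqref{eq-quarter} gives the bound on $\tau$.
\end{proof}

\begin{thm}\label{thm-CE}
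A typical polynomial satisfies the conclusion of Theorem {\rm B}.
\end{thm}

\begin{proof}
By \eqref{eq-log} we have $p^{-k}\Lambda^{n_i(k)}\ge\rad H(U_i(k))\ge k^{-C}$ for large $k$. Together with Lemma \ref{lem-time}, this shows that $n_i(k)/k$ stays between two positive constants.

Given a large $n$, choose $k$ with $n_i(k)\le n<n_i(k+1)$. The map $f^n$ sends $U_i(k+1)$ regularly onto a non-critical ball $B$. By \eqref{eq-step} and Lemma \ref{lem-time}, $B$ is mapped onto $H(U_i(k+1))$ in $O(\log k)$ steps. So $\rad B\ge k^{-C}$. Therefore $|(f^n)'(v_i)|=p^{k+1}\rad B\ge p^kk^{-C}$, and $f^n(v_i)$ is at distance at least $k^{-C}$ from all critical points. Since $k$ is comparable to $n$, the theorem follows.
\end{proof}

The last step uses a tower of the kind introduced by Hofbauer \cite{Ho}.

\begin{thm}\label{thm-decomposition}
A typical polynomial satisfies the conclusion of Theorem {\rm A}.
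\end{thm}

\begin{proof}
A point of $\Qp\setminus J(f)$ lies in an escaping ball or in a bounded ball. Let $I$ and $A$ be the corresponding sets. The balls in 2) are those of Proposition \ref{prop-fatou}. In the normalized coordinate, the return map of such a ball is a polynomial over $\Qp$ which preserves the unit disk of $\Cp$. So it belongs to $\Zp[x]$. Its degree is at least $2$, and \cite[Theorem A]{FL} applies. It remains to study almost every point of $J(f)\cap\Qp\subset B_0$.

Consider pairs $(D,x)$, where $D$ is a deep or core ball and $x\in D\cap\Qp$. Let $D'$ be the child of $D$ containing $x$. If $D'$ is mixed, put
$$\mathbf n(D,x)=n(D'),\qquad G(D,x)=\bigl(H(D'),f^{n(D')}(x)\bigr).$$
Otherwise the orbit of $(D,x)$ is \emph{killed}. Write $G^t(D_0,x)=(D_t,f^{n_t}(x))$. Then $f^{n_t}$ is a similarity from the ball of level $\lev D_0+t$ around $x$ onto $D_t$. So the orbit is never killed if and only if $x\in J(f)$, and
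\begin{equation}\label{eq-der}
|(f^{n_t})'(x)|=p^{\,t+\lev D_0-\lev D_t}.
\end{equation}
Moreover, if $x$ is uniformly distributed in $D_0\cap\Qp$, then $(D_t)$ is a Markov chain in which each child is chosen with probability $1/p$.

Let $\mathcal V(D)=2^{\lev D}$, and let $\mathcal V=0$ after killing. By Lemma \ref{lem-deep} and \eqref{eq-quarter}, a deep ball of level $j$ is followed with probability $1/p$ by its central child. Otherwise it is followed by killing or by a ball of level at most $\max(j/4+1,j_1)$. As $2/p\le2/3$,
$$\mathbb E\bigl(\mathcal V(D_{t+1})\mid D_t\bigr)\le\tfrac34\mathcal V(D_t)+C .$$
The set of balls with $\mathcal V\le8C$ is finite, and outside it the right side is at most $\frac78\mathcal V(D_t)$. So the chain is almost surely killed or visits this set infinitely often. In the second case it enters one of finitely many recurrent classes. By Foster's criterion \cite{MT}, each class is positive recurrent, and its stationary law $\pi$ satisfies $\sum\pi(D)\mathcal V(D)\le4C$.

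Fix a class. Let $\widehat\mu$ be the measure under which $D$ has law $\pi$ and $x$ is uniform in $D\cap\Qp$. The successive children determine $x$. So $(G,\widehat\mu)$ is isomorphic to the shift of a stationary irreducible chain, and it is ergodic. The mean time $\bar n=\int\mathbf n\,d\widehat\mu$ is finite by Lemma \ref{lem-time}, and $n_t/t\to\bar n$ almost everywhere. Applying \eqref{eq-der} at the times when $D_t=D_0$ gives $\Lambda^{\bar n}\ge p$, so $\bar n>0$. Put
$$\mu=\frac1{\bar n}\int\sum_{0\le j<\mathbf n(D,x)}\delta_{f^j(x)}\,d\widehat\mu(D,x).$$
This is a probability measure on $J(f)\cap\Qp$. It is absolutely continuous, being a countable combination of images of Haar measures under similarities.

By the ergodic theorem for $G$, and because $n_{t+1}/n_t\to1$, the point $x$ is in the basin of $\mu$ for $\widehat\mu$-almost every $(D,x)$. So $\mu$ is $f$-invariant. Its basin is invariant and hence has full $\mu$-measure, so $\mu$ is ergodic. The function $\log|f'|$ is bounded above on $B_0$. The ergodic theorem for $\mu$, together with \eqref{eq-der} at the times when $D_t=D_0$, gives
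$$\int\log|f'|\,d\mu=\frac{\log p}{\bar n}>0 .$$

Finally, start the chain at $D_0=B_0$. Almost every $x\in J(f)\cap\Qp$ reaches a recurrent class, and is then uniformly distributed in a ball of that class. So it lies in the basin of one of the finitely many measures $\mu$. These basins do not meet $I$ or $A$, and the proof is complete.
\end{proof}

\section{Subhyperbolic and non-hyperbolic polynomials}\label{sec-examples}

In a box the digits can also be prescribed. This gives Theorem C.

\begin{thm}\label{thm-sub}
The polynomials which are subhyperbolic over $\Qp$ are dense in $\Pd$.
\end{thm}

\begin{proof}
Let $f_0$ have simple critical points. Take the box of Proposition \ref{prop-trans}, which is as small as we like because $L$ can be large. Refine as in Lemma \ref{lem-progress}, always with the digit $0$. By compactness some polynomial $f$ belongs to all the resulting boxes. A critical point of $f$ in $J(f)\cap\Qp$ is some $c_i$ whose index never dies, and so is refined infinitely often.

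Suppose the open node of $i$ has at some stage a deep hit $D_l(j)$ and time $n$. Then the later hits are $D_l(j+1),D_l(j+2),\dots$, all with time $n$. Hence $f^n(v_i)=c_l$.

Otherwise all these hits are core balls, and each determines the child chosen in it and the next hit. So the hit of $U_i(k)$ determines all the smaller balls around $f^{n_i(k)}(v_i)$, and hence this point itself. Thus $f^{n_i(k)}(v_i)$ takes finitely many values. Also $n_i(k)\to\infty$, since the balls $U_i(k)$ shrink and their hits do not. So $c_i$ has a finite orbit.

Each critical point in $J(f)\cap\Qp$ therefore has a finite orbit or is mapped to such a critical point. As there are finitely many of them, they all have finite orbits.
\end{proof}

\begin{thm}\label{thm-example}
Let $p=13$. There is a non-empty open set of $f\in\mathcal P_{12}$ such that $J(f)\cap\Qp$ contains $\Zp$ and a critical point.
\end{thm}

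\begin{proof}
Put $b=p^{-6}$ and
$$g(z)=z^6+pz,\qquad h(w)=1+\frac{w(w^2-1)(w-2)^2}{p}.$$
Consider the open set of $f\in\mathcal P_{12}$ such that
\begin{equation}\label{eq-example}
\frac{f(z)-b}{p}-g(z)\in p^5\Zp[z],\qquad f(b+pw)-h(w)\in p^5\Zp[w].
\end{equation}

This set is not empty. Indeed, $P_1=b+pg(z)$ and $P_2=h((z-b)/p)$ have norm at most $p^{36}$ on $D(0,|b|)$. By the Chinese remainder theorem in $\Zp[z/b]$, there is $f$ of degree at most $12$, with the same bound, such that $(z/b)^7$ divides $f-P_1$ and $(z/b-1)^6$ divides $f-P_2$. Then $|f-P_1|\le p^{36-42}$ on $D(0,1)$ and $|f-P_2|\le p^{36-42}$ on $D(b,1/p)$. This gives \eqref{eq-example}, and a small perturbation makes the degree equal to $12$.

Let $f$ satisfy \eqref{eq-example}. Then $f^2-h\circ g\in p^4\Zp[z]$. For $z\in\Zp$ we have $g(z)\equiv0$ or $\pm1$ modulo $13$, and on these three residue classes $|h|\le1$ and $|h'|=p$. Hence $f^2(\Zp)\subset\Zp$. On $\Zp^*$ we have $|(f^2)'|=p$. On $p\Zp$ we have $|(f^2)'|=1$ and $f^2(p\Zp)\subset1+p\Zp$. So $|(f^4)'|\ge p$ on $\Zp$. The orbits of points of $\Zp$ are bounded and their derivatives are not, so $\Zp\subset J(f)$.

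Finally, $2$ is a simple root of $ph'$ modulo $p$, and $h(2+p\Zp)\subset\Zp$. By Hensel's lemma, $f$ has a critical point $c=b+pw$ with $w\in2+p\Zp$. Then $f(c)\in\Zp$, and so $c\in J(f)$.
\end{proof}

\end{document}
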